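\documentclass[10pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\Msa}{\mathcal M_{\rm sa}}
\newcommand{\E}{\mathcal E}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dd}{\,\mathrm d}

\title[Euclidean distortion in noncommutative $L_1$ spaces]
{Euclidean distortion of finite subsets of noncommutative $L_1$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every $n$-point subset of the trace class, or of the predual of any von Neumann algebra, embeds into Hilbert space with distortion $O(\sqrt{\log n}\,\log\log n)$. The exponent $1/2$ is optimal. The embedding is built by integrating two dissipation inequalities along a heat flow, one for a noncommutative $L_q$-norm with $q$ close to $1$ and one for the entropy. As an application, the distortion needed to reduce $n$ points of the trace class to polylogarithmic dimension is $(\log n)^{1/2+o(1)}$.
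\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Euclidean distortion is a central invariant of finite metric spaces, both in Banach space geometry and in the design of algorithms (cf.\ \cite{JL,Bourgain,LLR,ALN}). For a finite metric space $(V,d)$, it is the least $D=c_2(V)$ for which some map $\Xi$ from $V$ to a Hilbert space satisfies
\[
 d(i,j)\le\|\Xi(i)-\Xi(j)\|\le D\,d(i,j),\qquad i,j\in V.
\]
For a Banach space $X$, let $c_2^n(X)$ be the supremum of $c_2(V)$ over the $n$-point subsets $V$ of $X$. The problem of finding the growth of $c_2^n(X)$ goes back to Johnson and Lindenstrauss \cite{JL}. Bourgain \cite{Bourgain} proved that $c_2^n(X)\lesssim\log n$ for every $X$, and expanders show that this is attained by $\ell_\infty$ \cite{LLR}. The most studied example is $X=L_1$, where
\[
 c_2^n(L_1)\approx\sqrt{\log n}.
\]
The lower bound is due to Enflo \cite{Enflo}. Building on Arora, Rao and Vazirani \cite{ARV}, the upper bounds $(\log n)^{3/4}$, $\sqrt{\log n}\log\log n$ and $\sqrt{\log n}$ were obtained in turn by Chawla, Gupta and R\"acke \cite{CGR}, by Arora, Lee and Naor \cite{ALN}, and by Chang, Naor and Ren \cite{CNR}.

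The noncommutative version of the problem concerns the trace class $S_1$. It asks in particular how well the trace distances among $n$ quantum states can be represented in Euclidean space. The results just quoted apply to $L_1$ because $\|x-y\|_1^{1/2}$ is a Hilbertian metric there. This is false in $S_1$, and $S_1$ admits no bi-Lipschitz embedding into $L_1$ (see \cite{NPS}). On the other hand, expanders embed badly into $S_1$ \cite[Section~6]{GJXZ}, so they give no obstruction. We are not aware of any upper bound for $c_2^n(S_1)$ in the literature that improves on Bourgain's.

Our purpose is to determine the exponent of $\log n$, for $S_1$ and for all noncommutative $L_1$ spaces. The following theorem is proved in Sections~\ref{sec:tracial} and~\ref{sec:nontracial}.

\begin{theorem}\label{thm:main}
There is a universal constant $C$ such that, for every von Neumann algebra $\M$ and every $n\ge3$,
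\begin{equation}\label{eq:main}
 c_2^n(\M_*)\le C\sqrt{\log n}\,\log\log n .
\end{equation}
In particular,
\begin{equation}\label{eq:main-S1}
 \sqrt{\log n}\lesssim c_2^n(S_1)\lesssim\sqrt{\log n}\,\log\log n .
\end{equation}
\end{theorem}

Thus $c_2^n(S_1)=(\log n)^{1/2+o(1)}$, and the bound of \cite{ALN} for $L_1$ holds without commutativity. We do not know whether the factor $\log\log n$ can be removed.

The method comes from the work of Gao, Junge, Xu and Zhang \cite{GJXZ} on noncommutative $L_p$-Poincar\'e inequalities. They follow $\tau(x^q)$, $1<q<2$, along a heat flow, and convert its dissipation into a norm estimate by a weighted Cauchy--Schwarz inequality, at the price of a factor $(q-1)^{-1/2}$. They keep their constants under control as $q\downarrow1$ by writing a power as a positive superposition of shifted functions.

We use the same two devices to construct embeddings. First, the dissipation of $\|x\|_q^2$ dominates a Hilbertian energy, and by weighted Cauchy--Schwarz the corresponding Hilbertian metric dominates the $L_q$-distance. Second, a superposition over imaginary shifts shows that the Mazur map $L_1\to L_q$ has bounded constants as $q\downarrow 1$. For $q-1\approx1/\log\log n$ it therefore preserves distances, up to a constant, over a polylogarithmic range of scales. We run a heat flow on the finite set itself and apply these facts at each dyadic time. The total cost is bounded by the entropy dissipated by the heat kernel, which is at most $\log(2n)$. No chaining argument of the type in \cite{ARV} is used.

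Several other ingredients have precedents. H\"older estimates for noncommutative Mazur maps are due to Ricard \cite{Ricard}; see also Ando \cite{Ando} for positive operators. Naor, Pisier and Schechtman \cite{NPS} passed from a $k$-dimensional subspace of $S_1$ to $S_q$, $q=1+1/\log k$, by a linear map. Localization followed by a Mazur map is the basis of the estimate of Naor and Ren \cite{NR} for $c_2^n(L_p)$, $p>2$. Proposition~\ref{prop:dissipation} below is a form of Pisier's martingale cotype argument \cite{Pisier}. Bounds for the displacement of a random walk in terms of entropy go back to Varopoulos and Carne \cite{Varopoulos,Carne}, and our proof is close to \cite{BDKY}. Heat kernel entropy was applied to electrical flows in \cite{GNS}. Other metric invariants of noncommutative $L_1$ spaces were recently studied in \cite{JLW,LWZ}; in particular, $S_1$ has sharp metric cotype $2$ \cite{JLW}.

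Section~\ref{sec:prelim} collects background and introduces the heat flow. Section~\ref{sec:gradient} derives gradient estimates from the dissipation of the $L_q$-norm, and Section~\ref{sec:entropy} derives displacement estimates from the dissipation of entropy. In Section~\ref{sec:tracial} we combine them to prove \eqref{eq:main} for tracial algebras, and Section~\ref{sec:nontracial} removes the trace. Applications are given in Section~\ref{sec:applications}.

\smallskip
{\bf Notation.} We write $X\lesssim Y$ if $X\le CY$ for a universal constant $C$, and $X\approx Y$ if $X\lesssim Y\lesssim X$. For $\theta>0$ and a real number or self-adjoint operator $x$, we set $x^{[\theta]}=\sgn(x)|x|^\theta$. Hilbert spaces that are targets of embeddings are regarded as real.

\section{Preliminaries}\label{sec:prelim}

\subsection{Noncommutative $L_p$ spaces}
Until Section~\ref{sec:nontracial}, $\M$ is a von Neumann algebra with a normal faithful tracial state $\tau$, its self-adjoint part is $\Msa$, and $\|x\|_p=\tau(|x|^p)^{1/p}$. Only bounded operators will occur.

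For $u,v\in\Msa$, left multiplication $L_u$ and right multiplication $R_v$ are commuting self-adjoint operators on $L_2(\M)$. Hence $\kappa(L_u,R_v)$ is defined for every continuous function $\kappa$ on $\R^2$. If $\kappa(s,t)=g(s)h(t)$, this operator sends $w$ to $g(u)wh(v)$. In particular, for finitely many continuous functions $g_j,h_j$,
\begin{equation}\label{eq:klein}
 \sum_j g_j(s)h_j(t)\ge0\ \text{ on }\R^2
 \quad\Longrightarrow\quad
 \sum_j\tau\bigl(g_j(u)h_j(v)\bigr)\ge0 .
\end{equation}

Let $\mu_t(x)$, $t>0$, be the generalized singular numbers of $x$. We use the following facts from \cite{FK}:
\[
 \mu_t(x^*)=\mu_t(x)\le\|x\|_\infty,\qquad
 \mu_t(yxz)\le\|y\|_\infty\mu_t(x)\|z\|_\infty,\qquad
 \|x\|_p^p=\int_0^\infty\mu_t(x)^p\dd t,
\]
and $x\mapsto\int_0^T\mu_t(x)\dd t$ is a norm for each $T>0$. We also recall that for $1<q<2$ the function $u\mapsto\|u\|_q^2$ is continuously differentiable on the self-adjoint part of $L_q(\M)$, with derivative
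\begin{equation}\label{eq:derivative}
 z\longmapsto 2\|u\|_q^{2-q}\,\tau\bigl(u^{[q-1]}z\bigr).
\end{equation}

\subsection{Euclidean distortion}
Let $(V,d)$ be a metric space with $n\ge3$ points. A \emph{weight} is a symmetric matrix $a=(a_{kl})_{k,l\in V}$ with zero diagonal and positive off-diagonal entries. For a Hilbert space valued function $g$ on $V$, put
\[
 \E_a(g)=\sum_{k,l}a_{kl}\|g(k)-g(l)\|^2 .
\]
The next lemma is the usual duality for Euclidean distortion, cf.\ \cite{LLR}.

\begin{lemma}\label{lem:duality}
Let $D\ge1$. Suppose that for every weight $a$ with $\sum_{k,l}a_{kl}d(k,l)^2=1$ there is a Hilbert space valued map $\Xi$ such that $\|\Xi(k)-\Xi(l)\|\ge d(k,l)$ for all $k,l$ and $\E_a(\Xi)\le D^2$. Then $c_2(V)\le D$.
\end{lemma}

\begin{proof}
We work with symmetric matrices with zero diagonal, ordered entrywise, and write $d^2=(d(k,l)^2)$. The set $\mathcal C$ of matrices $e\ge d^2$ of squared Hilbertian distances is closed and convex. If $c_2(V)>D$, it is disjoint from the compact box $\{d^2\le e\le D^2d^2\}$. Strict separation gives a matrix $w$, with entrywise positive and negative parts $w_\pm$, such that
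\[
 \inf_{e\in\mathcal C}\langle w,e\rangle>D^2\langle w_+,d^2\rangle-\langle w_-,d^2\rangle .
\]
As $e\ge d^2$ on $\mathcal C$, we get $\inf_{\mathcal C}\langle w_+,e\rangle>D^2\langle w_+,d^2\rangle$. This strict inequality persists when a small positive number is added to the off-diagonal entries of $w_+$. After normalization we obtain a weight that violates the hypothesis.
\end{proof}

We also need the truncation of Hilbert space used in \cite{MN}. The Gaussian kernel is positive definite \cite{Schoenberg}. So for every Hilbert space and every $\delta>0$ there is a map $\Theta_\delta$ into another Hilbert space with
\[
 \langle\Theta_\delta(\xi),\Theta_\delta(\eta)\rangle=\delta^2e^{-\|\xi-\eta\|^2/(2\delta^2)} .
\]
It satisfies $\|\Theta_\delta(\xi)\|=\delta$ and
\begin{equation}\label{eq:truncation}
 \tfrac12\min\{\|\xi-\eta\|^2,\delta^2\}\le\|\Theta_\delta(\xi)-\Theta_\delta(\eta)\|^2\le\|\xi-\eta\|^2 .
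\end{equation}

\subsection{A heat flow adapted to the metric}\label{sec:flow}
Fix a weight $a$ with $\sum_{k,l}a_{kl}d(k,l)^2=1$, and set
\[
 \pi_k=\frac1n+\sum_l a_{kl}d(k,l)^2,\qquad H=\log(2n).
\]
Then $\pi_k\ge1/n$ and $\sum_k\pi_k=2$. Define
\[
 Ag(k)=\frac1{\pi_k}\sum_l a_{kl}\bigl(g(k)-g(l)\bigr),\qquad
 \Gamma(g)(k)=\frac1{\pi_k}\sum_l a_{kl}\|g(k)-g(l)\|^2,
\]
the second for Hilbert space valued $g$. The measure $\pi$ is chosen so that
\begin{equation}\label{eq:unit-speed}
 \frac1{\pi_k}\sum_l a_{kl}d(k,l)^2\le1,\qquad k\in V.
\end{equation}
The Markov semigroup $T_t=e^{-tA}$ is symmetric with respect to $\pi$. It acts on scalar and vector-valued functions by
\[
 T_tg(c)=\sum_k\pi_k\,p_t(c,k)\,g(k),
\]
where $p_t(c,k)=p_t(k,c)>0$ for $t>0$ and $\sum_k\pi_kp_t(c,k)=1$.

\section{Gradient estimates from the dissipation of the $L_q$-norm}\label{sec:gradient}

In this section $1<q<2$. For $u,v\in\Msa$, define
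\begin{align*}
 \phi(u)&=\|u\|_q^{1-q/2}\,u^{[q/2]}\in L_2(\M),\\
 B(v,u)&=\|v\|_q^2-\|u\|_q^2-2\|u\|_q^{2-q}\,\tau\bigl(u^{[q-1]}(v-u)\bigr).
\end{align*}
Note that $\|\phi(u)\|_2=\|u\|_q$. We will place $\|\phi(u)-\phi(v)\|_2^2$ between $\|u-v\|_q^2$ and $B(v,u)$, and then integrate along the flow. We start with a scalar inequality.

\begin{lemma}\label{lem:scalar}
For all $s,t\in\R$,
\[
 |t|^q-|s|^q-q\,s^{[q-1]}(t-s)\ge\frac{q-1}2\bigl(t^{[q/2]}-s^{[q/2]}\bigr)^2 .
\]
\end{lemma}

\begin{proof}
The case $s=0$ is clear, so by homogeneity and symmetry we may take $s=1$. For $t\ge0$, the left side minus $(q-1)(t^{q/2}-1)^2$ equals
\[
 (2-q)t^q+2(q-1)t^{q/2}-qt,
\]
which is nonnegative by the weighted arithmetic--geometric mean inequality. For $t<0$, the left side is
\[
 |t|^q+q-1+q|t|\ge(q-1)(|t|^q+1)\ge\frac{q-1}2\bigl(|t|^{q/2}+1\bigr)^2 . \qedhere
\]
\end{proof}

The first inequality below is a two-point version of the weighted Cauchy--Schwarz inequality of \cite[Lemma~3.2]{GJXZ}.

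\begin{lemma}\label{lem:sandwich}
For all $u,v\in\Msa$,
\[
 \|u-v\|_q\le6\,\|\phi(u)-\phi(v)\|_2,
 \qquad
 \|\phi(u)-\phi(v)\|_2^2\le\frac6{q-1}\,B(v,u).
\]
\end{lemma}

\begin{proof}
Write $\alpha=\|u\|_q$, $\beta=\|v\|_q$ and $\Delta=\alpha^{1-q/2}\|u^{[q/2]}-v^{[q/2]}\|_2$. The $L_2$-norm of $\phi(v)-\alpha^{1-q/2}v^{[q/2]}$ is $|\beta-\alpha^{1-q/2}\beta^{q/2}|\le|\alpha-\beta|$. Hence
\begin{equation}\label{eq:Delta}
 \bigl|\,\|\phi(u)-\phi(v)\|_2-\Delta\,\bigr|\le|\alpha-\beta| .
\end{equation}

For the first inequality we may assume $\alpha\ge\beta$. Let
\[
 \kappa(s,t)=\frac{s-t}{s^{[q/2]}-t^{[q/2]}},
\]
extended continuously to $s=t$. The mean value theorem for $y\mapsto y^{[2/q]}$ gives $\kappa(s,t)^2\le4(|s|^{2-q}+|t|^{2-q})$. Moreover,
\[
 u-v=\kappa(L_u,R_v)\bigl(u^{[q/2]}-v^{[q/2]}\bigr).
\]
Let $w\in\M$ with $\|w\|_{q/(q-1)}\le1$. By H\"older's inequality,
\[
 \|\kappa(L_u,R_v)w\|_2^2\le4\bigl\||u|^{1-q/2}w\bigr\|_2^2+4\bigl\|w|v|^{1-q/2}\bigr\|_2^2\le8\alpha^{2-q}.
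\]
So $|\tau(w^*(u-v))|\le3\Delta$ by Cauchy--Schwarz, and therefore $\|u-v\|_q\le3\Delta$. Since $|\alpha-\beta|\le\|\phi(u)-\phi(v)\|_2$, \eqref{eq:Delta} gives $\Delta\le2\|\phi(u)-\phi(v)\|_2$.

For the second inequality, $\alpha$ and $\beta$ are arbitrary. H\"older's inequality gives
\[
 B(v,u)=\alpha^2+\beta^2-2\alpha^{2-q}\tau\bigl(u^{[q-1]}v\bigr)\ge(\alpha-\beta)^2 .
\]
By convexity of $t\mapsto t^{2/q}$ we have $\beta^2-\alpha^2\ge\frac2q\alpha^{2-q}(\beta^q-\alpha^q)$. Together with Lemma~\ref{lem:scalar} and \eqref{eq:klein}, this yields
\[
 B(v,u)\ge\frac2q\,\alpha^{2-q}\,\tau\bigl(|v|^q-|u|^q-q\,u^{[q-1]}(v-u)\bigr)\ge\frac{q-1}q\,\Delta^2 .
\]
Now apply \eqref{eq:Delta} and $(\sqrt q+\sqrt{q-1})^2\le6$.
\end{proof}

\begin{proposition}\label{prop:dissipation}
Let $G:V\to\Msa$, $c\in V$ and $t>0$. Then
\[
 \int_0^t T_{t-h}\bigl[\Gamma(\phi\circ T_hG)\bigr](c)\dd h\le\frac6{q-1}\,T_t\bigl[\|G\|_q^2\bigr](c).
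\]
\end{proposition}

\begin{proof}
Put $G_h=T_hG$. By \eqref{eq:derivative} and the definition of $A$,
\[
 -\frac{\mathrm d}{\mathrm dh}\,T_{t-h}\bigl[\|G_h\|_q^2\bigr]=T_{t-h}W_h,
 \qquad
 W_h(k)=\frac1{\pi_k}\sum_l a_{kl}\,B\bigl(G_h(l),G_h(k)\bigr).
\]
Lemma~\ref{lem:sandwich} gives $\Gamma(\phi\circ G_h)\le\frac6{q-1}W_h$. Integrate over $h\in[0,t]$ and drop the term $-\|G_t(c)\|_q^2$.
\end{proof}

\section{Displacement estimates from the dissipation of entropy}\label{sec:entropy}

The results of this section hold for any finite metric space. For $c\in V$ and $t>0$, define
\[
 I_c(t)=\frac12\sum_{k,l}a_{kl}\bigl(p_t(c,k)-p_t(c,l)\bigr)\bigl(\log p_t(c,k)-\log p_t(c,l)\bigr),
\]
and
\[
 I(t)=\sum_c\pi_cI_c(t),\qquad
 \lambda_c(t)=\int_0^t\sqrt{I_c(r)}\dd r,\qquad
 \lambda(t)=\int_0^t\sqrt{I(r)}\dd r .
\]
The inequality $(x-y)(\log x-\log y)\ge4(\sqrt x-\sqrt y)^2$ and Minkowski's inequality give, respectively,
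\begin{equation}\label{eq:hellinger}
 \E_a\bigl(\sqrt{p_t(c,\cdot)}\bigr)\le\tfrac12I_c(t),
 \qquad
 \sum_c\pi_c\lambda_c(t)^2\le\lambda(t)^2 .
\end{equation}

\begin{lemma}\label{lem:entropy}
For all $c\in V$ and $t>0$ we have $\lambda_c(t)\le\sqrt{tH}$. Moreover,
\[
 \int_0^\infty I(t)\dd t\le2H,\qquad \sum_{s\in2^{\Z}}\frac{\lambda(s)^2}{s}\le16H .
\]
\end{lemma}

\begin{proof}
The entropy $\sum_k\pi_kp_t(c,k)\log p_t(c,k)$ has derivative $-I_c(t)$. It tends to $\log(1/\pi_c)\le\log n$ as $t\to0$, and it is at least $-\log2$ by Jensen's inequality. Hence $\int_0^\infty I_c\le H$, which gives the first two assertions. Since $\lambda$ is increasing, Hardy's inequality gives
\[
 \sum_{s\in2^{\Z}}\frac{\lambda(s)^2}s\le2\int_0^\infty\frac{\lambda(t)^2}{t^2}\dd t\le8\int_0^\infty I(t)\dd t . \qedhere
\]
\end{proof}

For $\rho>0$, write
\[
 d_\rho=\min\{d,\rho\},\qquad Q_\rho=\sum_{k,l}a_{kl}\,d_\rho(k,l)^4 .
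\]

\begin{proposition}\label{prop:speed}
For all $c\in V$ and $t,\rho>0$,
\begin{align}
 T_t[d(c,\cdot)](c)&\le\lambda_c(t),\label{eq:first-moment}\\
 \sum_{c'}\pi_{c'}\,T_t\bigl[d_\rho(c',\cdot)^2\bigr](c')&\le4\lambda(t)^2+Q_\rho .\label{eq:second-moment}
\end{align}
\end{proposition}

\begin{proof}
Let $g:V\to\R$ and abbreviate $p_k=p_t(c,k)$. Then
\[
 \frac{\mathrm d}{\mathrm dt}T_tg(c)=\sum_{(k,l):\,p_k>p_l}a_{kl}(p_k-p_l)\bigl(g(l)-g(k)\bigr).
\]
In this sum $p_k-p_l\le2\sqrt{p_k}\,(\sqrt{p_k}-\sqrt{p_l})$. By \eqref{eq:hellinger}, the sum of $a_{kl}(\sqrt{p_k}-\sqrt{p_l})^2$ over the same pairs is at most $I_c(t)/4$. So Cauchy--Schwarz gives
\begin{equation}\label{eq:cs}
 \frac{\mathrm d}{\mathrm dt}T_tg(c)\le\bigl(I_c(t)\;T_t[\Gamma(g)](c)\bigr)^{1/2}.
\end{equation}
For $g=d(c,\cdot)$ we have $g(c)=0$, and $\Gamma(g)\le1$ by \eqref{eq:unit-speed}. This proves \eqref{eq:first-moment}.

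Next take $g=d_\rho(c,\cdot)^2$. Since $d_\rho$ is a metric,
\[
 |g(l)-g(k)|\le2d_\rho(c,k)\,d(k,l)+d_\rho(k,l)^2,
\]
and \eqref{eq:unit-speed} gives
\[
 \Gamma(g)(k)\le8g(k)+\frac2{\pi_k}\sum_l a_{kl}\,d_\rho(k,l)^4 .
\]
Let $Y(t)$ be the left side of \eqref{eq:second-moment}. We sum \eqref{eq:cs} against $\pi_c$, and use Cauchy--Schwarz and the invariance of $\pi$. This gives
\[
 Y'\le\sqrt I\,\sqrt{8Y+2Q_\rho}.
\]
As $Y(0)=0$, it follows that $\sqrt{8Y+2Q_\rho}\le\sqrt{2Q_\rho}+4\lambda$. Squaring gives \eqref{eq:second-moment}.
\end{proof}

\section{Euclidean embeddings from the heat flow---Tracial case}\label{sec:tracial}

The estimate of Section~\ref{sec:gradient} degenerates at $q=1$. We therefore first move from $L_1$ to $L_q$, with constants that stay bounded as $q\downarrow1$.

\subsection{From $L_1$ to $L_q$}
Estimates of the following kind are due to Ricard \cite{Ricard}. Since uniformity in $q$ is essential here, we give a proof by superposition of shifts.

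\begin{lemma}\label{lem:mazur}
Let $1<q<2$ and $x,y\in\Msa$. Then
\begin{align}
 \bigl\|x^{[1/q]}-y^{[1/q]}\bigr\|_q&\le q\,\|x-y\|_1^{1/q},\label{eq:mazur-up}\\
 \|x-y\|_1&\le3\max\{\|x\|_1,\|y\|_1\}^{1-1/q}\,\bigl\|x^{[1/q]}-y^{[1/q]}\bigr\|_q .\label{eq:mazur-down}
\end{align}
\end{lemma}

\begin{proof}
Let $\theta=1/q$ and $c_\theta=\frac2\pi\cos\frac{\pi\theta}2$, so that $c_\theta\le1-\theta$. We have the norm convergent integral
\[
 x^{[\theta]}=c_\theta\int_0^\infty\operatorname{Re}\bigl[(x+\mathrm is)^{-1}\bigr]\,s^\theta\dd s .
\]
Put
\[
 D_s=(x+\mathrm is)^{-1}-(y+\mathrm is)^{-1}=(x+\mathrm is)^{-1}(y-x)(y+\mathrm is)^{-1}.
\]
Both resolvents lie at distance $1/(2s)$ from the scalar $-\mathrm i/(2s)$, so $\|D_s\|_\infty\le1/s$. Thus $\mu_t(D_s)\le\min\{s^{-1},s^{-2}\mu_t(x-y)\}$, and for every $T>0$,
\begin{align*}
 \int_0^T\mu_t\bigl(x^{[\theta]}-y^{[\theta]}\bigr)\dd t
 &\le c_\theta\int_0^T\!\!\int_0^\infty\min\Bigl\{\frac1s,\frac{\mu_t(x-y)}{s^2}\Bigr\}s^\theta\dd s\dd t\\
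 &=\frac{c_\theta}{\theta(1-\theta)}\int_0^T\mu_t(x-y)^\theta\dd t
 \le q\int_0^T\mu_t(x-y)^\theta\dd t .
\end{align*}
By the Hardy--Littlewood--P\'olya theorem, this submajorization of decreasing functions implies the same inequality for their $L_q$-norms. That is \eqref{eq:mazur-up}.

Now let $u=x^{[\theta]}$, $v=y^{[\theta]}$ and $z=u-v$. Define
\[
 P_s(t)=\frac{t^2}{t^2+s^2},\qquad U_s(t)=\frac{st}{t^2+s^2},\qquad
 \mathrm d\nu(s)=\frac2\pi\sin\frac{\pi(q-1)}2\;s^{q-2}\dd s .
\]
Then $P_s^2+U_s^2=P_s$ and $\int_0^\infty P_s(t)\dd\nu(s)=|t|^{q-1}$. One checks that
\[
 tP_s(t)-t'P_s(t')=(t-t')\bigl(P_s(t)+P_s(t')-P_s(t)P_s(t')+U_s(t)U_s(t')\bigr).
\]
Evaluating at $(L_u,R_v)$, applying the result to $1$ and integrating in $\nu$, we get
\[
 x-y=|u|^{q-1}z+z|v|^{q-1}+\int_0^\infty\bigl(U_s(u)zU_s(v)-P_s(u)zP_s(v)\bigr)\dd\nu(s).
\]
For $b,b'\in\Msa$ we have $\|bzb'\|_1\le\frac12\tau(b^2|z|)+\frac12\tau(b'^2|z|)$. So the $L_1$-norm of the integral is at most
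\[
 \tfrac12\,\tau\bigl((|u|^{q-1}+|v|^{q-1})|z|\bigr).
\]
H\"older's inequality now gives $\|x-y\|_1\le3\max\{\|u\|_q,\|v\|_q\}^{q-1}\|z\|_q$, which is \eqref{eq:mazur-down}.
\end{proof}

\subsection{One range of distances}
Assume from now on that $d(k,l)=\|f(k)-f(l)\|_1$ for some $f:V\to\Msa$. We keep the weight $a$ and the notation of Section~\ref{sec:flow}, and set
\[
 m=8+\lceil\log_2H\rceil,\qquad K=2^m,\qquad q=1+\frac1m .
\]
Thus $K\ge256H$ and $K^{1-1/q}\le2$. For $\delta\in K^{\Z}$, let
\[
 \rho(\delta)=4\delta\sqrt H,\qquad
 \mathcal S_\delta=\{s\in2^{\Z}:\ K^{-7}\delta^2\le s\le\delta^2\}.
\]
The set $\mathcal S_\delta$ has $N=7m+1$ elements.

\begin{proposition}\label{prop:window}
For every $\delta\in K^{\Z}$ there is a Hilbert space valued map $\Xi_\delta$ on $V$ such that
\begin{equation}\label{eq:window-lower}
 d(i,j)^2\lesssim m\,\|\Xi_\delta(i)-\Xi_\delta(j)\|^2
 \qquad\text{whenever }\ \delta/K<d(i,j)\le\delta,
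\end{equation}
and
\begin{equation}\label{eq:window-upper}
 \E_a(\Xi_\delta)\lesssim\int_{\delta^2}^{2\delta^2}I(r)\dd r
 +m\sum_{s\in\mathcal S_\delta}\frac{\lambda(4s)^2}s+m\,\frac{Q_{\rho(\delta)}}{\delta^2}.
\end{equation}
\end{proposition}

\begin{proof}
Write $\rho=\rho(\delta)$, $S=\delta^2$, $s_0=K^{-7}\delta^2$ and $\varepsilon=K^{-3}\delta$. The function $\omega(\eta)=\delta^{1-1/q}\eta^{1/q}$ is increasing and concave, and
\begin{equation}\label{eq:omega}
 \omega(\eta)\le8\max\{\eta,\varepsilon\},\qquad\eta\ge0 .
\end{equation}
We construct one map for each base point $c\in V$, and then glue these maps together with the heat kernel.

\medskip
\noindent\emph{\textbf{Step 1}: a chart around each base point.}
Let $\Pi$ be the radial retraction of $L_1(\M)$ onto the ball of radius $\rho$. It is $2$-Lipschitz and preserves $\Msa$. Define
\[
 F^c(k)=\delta^{1-1/q}\,\bigl(\Pi(f(k)-f(c))\bigr)^{[1/q]} .
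\]
By the definition and \eqref{eq:mazur-up}, for all $k,l\in V$,
\begin{equation}\label{eq:F-upper}
 \|F^c(k)\|_q=\omega\bigl(d_\rho(c,k)\bigr),\qquad
 \|F^c(k)-F^c(l)\|_q\le4\,\omega\bigl(d(k,l)\bigr).
\end{equation}
Since $\rho\le K\delta$, \eqref{eq:mazur-down} gives
\begin{equation}\label{eq:F-lower}
 d(i,j)\le6\,\|F^c(i)-F^c(j)\|_q\qquad\text{if }\ d(c,i)\le\rho\ \text{ and }\ d(c,j)\le\rho .
\end{equation}
From \eqref{eq:F-upper}, Jensen's inequality, \eqref{eq:first-moment} and \eqref{eq:omega}, we obtain
\begin{equation}\label{eq:F-smooth}
 \|F^c(k)-T_hF^c(k)\|_q\le4\,\omega(\lambda_k(h))\le32\max\{\lambda_k(h),\varepsilon\},\qquad h>0.
\end{equation}

\medskip
\noindent\emph{\textbf{Step 2}: decomposition along the flow.}
Let $\mathsf M_s=\frac1s\int_s^{2s}T_h\dd h$. Then $\mathsf M_{2s}=\frac12\mathsf M_s(T_s+T_{2s})$. For $s\in\mathcal S_\delta$, put
\[
 \widetilde G^c_s=F^c-\tfrac12(T_s+T_{2s})F^c\quad(s<S),\qquad \widetilde G^c_S=F^c .
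\]
By telescoping,
\[
 \mathsf M_{s_0}F^c=\sum_{s\in\mathcal S_\delta}\mathsf M_s\widetilde G^c_s .
\]
We discard the small values of these functions. Let $G^c_s(k)=\widetilde G^c_s(k)$ if $\|\widetilde G^c_s(k)\|_q>32\varepsilon$, and $G_s^c(k)=0$ otherwise. Then \eqref{eq:F-smooth}, \eqref{eq:F-upper} and \eqref{eq:omega} give
\begin{equation}\label{eq:G-size}
 \|G^c_s(k)\|_q\le32\,\lambda_k(2s)\quad(s<S),\qquad
 \|G^c_S(k)\|_q\le8\,d_\rho(c,k).
\end{equation}
By Lemma~\ref{lem:entropy}, $\lambda_k(2s_0)\le\sqrt{2s_0H}\le\varepsilon$. So $\|F^c(k)-\mathsf M_{s_0}F^c(k)\|_q\le32\varepsilon$ by \eqref{eq:F-smooth}. As each $\mathsf M_s$ is a Markov operator, we conclude that for every $k$,
\begin{equation}\label{eq:error}
 \Bigl\|F^c(k)-\sum_{s\in\mathcal S_\delta}\mathsf M_sG^c_s(k)\Bigr\|_q\le32(N+1)\varepsilon\le\frac{\delta}{24K}.
\end{equation}
The last inequality is $768(7m+2)\le4^m$, which holds for $m\ge8$.

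Define
\[
 \Phi^c(k)=\Bigl(h\mapsto s^{-1/2}\phi\bigl(T_hG^c_s(k)\bigr)\Bigr)_{s\in\mathcal S_\delta}
 \in\bigoplus_{s\in\mathcal S_\delta}L_2\bigl([s,2s];L_2(\M)\bigr).
\]
Suppose that $d(i,j)>\delta/K$ and that $i$ and $j$ are within distance $\rho$ of $c$. When \eqref{eq:error} is inserted in \eqref{eq:F-lower}, the errors contribute at most $\delta/(2K)\le d(i,j)/2$. Hence, by Lemma~\ref{lem:sandwich} and Cauchy--Schwarz,
\begin{equation}\label{eq:Phi-lower}
\begin{aligned}
 d(i,j)&\le12\sum_{s\in\mathcal S_\delta}\frac1s\int_s^{2s}\|T_hG_s^c(i)-T_hG_s^c(j)\|_q\dd h\\
 &\le72\sqrt N\,\|\Phi^c(i)-\Phi^c(j)\| .
\end{aligned}
\end{equation}

\medskip
\noindent\emph{\textbf{Step 3}: gluing, and the lower bound.}
Put $\Psi^c=\Theta_\delta\circ\Phi^c$, and let $\mathcal H$ be the Hilbert space in which these maps take their values. Define
\[
 \Xi_\delta(k)=\Bigl(r\mapsto\sqrt{\pi_c\,p_r(c,k)/S}\;\Psi^c(k)\Bigr)_{c\in V}
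 \in\bigoplus_{c\in V}L_2\bigl([S,2S];\mathcal H\bigr).
\]
If $\|\xi\|=\|\eta\|=\delta$ and $\alpha,\beta\ge0$, then
\begin{equation}\label{eq:cone}
 \|\alpha\xi-\beta\eta\|^2=\delta^2(\alpha-\beta)^2+\alpha\beta\|\xi-\eta\|^2\ge\frac{\alpha^2}4\|\xi-\eta\|^2,
\end{equation}
where the inequality follows from $\delta^2\ge\|\xi-\eta\|^2/4$.

Let $\delta/K<d(i,j)\le\delta$, and let $W=\{c:\ d(c,i)\le3\delta\sqrt H\}$. For $c\in W$, both $i$ and $j$ are within distance $\rho$ of $c$. So \eqref{eq:Phi-lower} and \eqref{eq:truncation} give
\[
 \|\Psi^c(i)-\Psi^c(j)\|^2\ge\frac{d(i,j)^2}{2\cdot72^2N},\qquad c\in W.
\]
For $r\le2S$ we have $\lambda_i(r)\le\delta\sqrt{2H}$. By \eqref{eq:first-moment} and Markov's inequality,
\[
 \sum_{c\in W}\pi_c\,p_r(c,i)\ge1-\frac{\sqrt2}3\ge\frac12 .
\]
Together with \eqref{eq:cone}, this proves \eqref{eq:window-lower}.

\medskip
\noindent\emph{\textbf{Step 4}: the energy.}
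We use the identity in \eqref{eq:cone}, the bound $\alpha\beta\le(\alpha^2+\beta^2)/2$, \eqref{eq:hellinger} and \eqref{eq:truncation}. Since $S=\delta^2$, they give
\[
 \E_a(\Xi_\delta)\le\frac12\int_S^{2S}I(r)\dd r+\sum_{s\in\mathcal S_\delta}J_s,
\]
where
\[
 J_s=\frac1{sS}\sum_c\pi_c\int_S^{2S}\!\!\int_s^{2s}T_r\bigl[\Gamma(\phi\circ T_hG^c_s)\bigr](c)\dd h\dd r .
\]
Change variables from $(r,h)$ to $(t,h)$ with $t=r+h$. Then $t\in[S,4S]$ and $h\in[0,t]$. The integrand is nonnegative, so Proposition~\ref{prop:dissipation} yields
\[
 J_s\le\frac{6m}{sS}\int_S^{4S}\sum_c\pi_c\,T_t\bigl[\|G^c_s\|_q^2\bigr](c)\dd t .
\]
For $s<S$, the bound in \eqref{eq:G-size} does not depend on $c$. By the invariance of $\pi$ and \eqref{eq:hellinger},
\[
 J_s\lesssim\frac ms\sum_k\pi_k\lambda_k(2s)^2\le\frac{m\,\lambda(4s)^2}s .
\]
For $s=S$, \eqref{eq:G-size} and \eqref{eq:second-moment} give
\[
 J_S\lesssim\frac mS\bigl(\lambda(4S)^2+Q_\rho\bigr).
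\]
Adding these estimates proves \eqref{eq:window-upper}.
\end{proof}

\subsection{Summation over all distances}

\begin{proof}[Proof of \eqref{eq:main} in the tracial case]
Let $V$ be an $n$-point subset of $L_1(\M)$. The map
\[
 x\longmapsto\begin{pmatrix}0&x\\x^*&0\end{pmatrix}
\]
is an isometry into the self-adjoint part of $L_1(M_2(\M))$, with the normalized trace. Bounded operators are dense there, and $c_2(V)$ depends continuously on the distances. So we may assume that $V\subseteq\Msa$.

Fix a weight $a$ with $\sum_{k,l}a_{kl}d(k,l)^2=1$. We sum the three terms in \eqref{eq:window-upper} over $\delta\in K^{\Z}$. The intervals $[\delta^2,2\delta^2]$ are disjoint, and every $s\in2^{\Z}$ lies in at most four of the sets $\mathcal S_\delta$. Hence Lemma~\ref{lem:entropy} gives
\[
 \sum_\delta\int_{\delta^2}^{2\delta^2}I(r)\dd r\le2H,\qquad
 \sum_\delta\sum_{s\in\mathcal S_\delta}\frac{\lambda(4s)^2}s\lesssim H .
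\]
Finally, $\delta^{-2}=16H\rho(\delta)^{-2}$, and the numbers $\rho(\delta)$ form a geometric progression of ratio $K$. Therefore
\[
 \sum_\delta\frac{Q_{\rho(\delta)}}{\delta^2}
 =16H\sum_{k\ne l}a_{kl}\,d(k,l)^2\sum_\delta
 \min\Bigl\{\frac{d(k,l)}{\rho(\delta)},\frac{\rho(\delta)}{d(k,l)}\Bigr\}^2\lesssim H .
\]
Thus $\sum_\delta\E_a(\Xi_\delta)\lesssim mH$.

Let $\Xi=C_0\sqrt m\,\bigoplus_\delta\Xi_\delta$, where $\delta$ runs over the finitely many elements of $K^{\Z}$ for which $(\delta/K,\delta]$ contains a distance of $V$. If $C_0$ is a large enough universal constant, \eqref{eq:window-lower} gives $\|\Xi(i)-\Xi(j)\|\ge d(i,j)$ for all $i,j$. Moreover $\E_a(\Xi)\lesssim m^2H$. By Lemma~\ref{lem:duality},
\[
 c_2(V)\lesssim m\sqrt H\lesssim\sqrt{\log n}\,\log\log n . \qedhere
\]
\end{proof}

\begin{remark}
The factor $m\approx\log\log n$ is the product of two factors $\sqrt m$. One is the constant $(q-1)^{-1/2}$ coming from Proposition~\ref{prop:dissipation}. The other comes from summing over $\mathcal S_\delta$ in \eqref{eq:Phi-lower}.
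\end{remark}

\section{Reduction to the tracial case}\label{sec:nontracial}

We use Haagerup's reduction theorem in the following form \cite[Theorem~3.1]{HJX}. If $\M$ is a $\sigma$-finite von Neumann algebra, then $\M_*$ embeds isometrically into a Banach space which is the closure of an increasing union of subspaces, each isometric to $L_1(\mathcal N,\tau)$ for a von Neumann algebra $\mathcal N$ with a normal faithful finite trace $\tau$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\M$ be any von Neumann algebra, and let $\psi_1,\dots,\psi_n\in\M_*$ be distinct. Let $e$ be the support of the positive normal functional $\sum_j(|\psi_j|+|\psi_j^*|)$. Then $e\M e$ is $\sigma$-finite and $\psi_j=\psi_j(e\,\cdot\,e)$, so restriction to $e\M e$ preserves the distances between the $\psi_j$. By the reduction theorem, for every $\eta>0$ these $n$ points embed with distortion at most $1+\eta$ into some $L_1(\mathcal N,\tau)$. After rescaling, $\tau$ is a state. Hence \eqref{eq:main} follows from the tracial case.

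The upper bound in \eqref{eq:main-S1} is the case $\M=B(\ell_2)$. For the lower bound, the diagonal of $S_1$ contains the Hamming cube $\{0,1\}^k$ with $k=\lfloor\log_2n\rfloor$, whose Euclidean distortion is $\sqrt k$ \cite{Enflo}.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Dimension reduction in the trace class}
Let $k_n^\alpha(S_1)$ be the least $k$ such that every $n$-point subset of $S_1$ embeds with distortion $\alpha$ into some $k$-dimensional linear subspace of $S_1$. Naor, Pisier and Schechtman \cite[Theorem~1]{NPS} proved that
\[
 k_n^\alpha(S_1)\ge n^{c/\alpha^2}
\]
for a universal $c>0$. In polylogarithmic dimension, their bound turns out to be sharp up to a power of $\log\log n$ in the distortion.

\begin{corollary}\label{cor:dimension}
Every $n$-point subset of the predual of a von Neumann algebra embeds into $\ell_1^k$, with $k\lesssim\log n$ and distortion $O(\sqrt{\log n}\log\log n)$. Consequently, for large $n$, the infimum $\alpha_n$ of those $\alpha$ for which $k_n^\alpha(S_1)\le(\log n)^2$ satisfies
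\[
 \sqrt{\frac{\log n}{\log\log n}}\lesssim\alpha_n\lesssim\sqrt{\log n}\,\log\log n .
\]
\end{corollary}

\begin{proof}
Any $n$ points of Hilbert space embed with distortion $2$ into $\ell_2^{k'}$ with $k'\lesssim\log n$ \cite{JL}, and $\ell_2^{k'}$ embeds with distortion $2$ into $\ell_1^k$ with $k\lesssim k'$ \cite{FLM}. Compose these maps with the one from Theorem~\ref{thm:main}. Since $\ell_1^k$ is a subspace of $S_1$, this also gives the upper bound on $\alpha_n$. The lower bound follows from $n^{c/\alpha^2}\le(\log n)^2$.
\end{proof}

\subsection{Operator-valued Dirichlet forms on graphs}
Every comparison of scalar Dirichlet forms on $n$ points transfers to the trace norm with a nearly logarithmic loss.

\begin{corollary}
Let $(a_{kl})$ and $(b_{kl})$ be nonnegative $n\times n$ matrices, $n\ge3$, such that
\[
 \sum_{k,l}b_{kl}(g_k-g_l)^2\le\sum_{k,l}a_{kl}(g_k-g_l)^2\qquad\text{for all }g\in\R^n .
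\]
Then for every von Neumann algebra $\M$ and all $x_1,\dots,x_n\in\M_*$,
\[
 \sum_{k,l}b_{kl}\|x_k-x_l\|^2\lesssim\log n\,(\log\log n)^2\sum_{k,l}a_{kl}\|x_k-x_l\|^2 .
\]
\end{corollary}

\begin{proof}
Summing over coordinates extends the hypothesis to Hilbert space valued $g$. Apply it to the images of $x_1,\dots,x_n$ under the embedding of Theorem~\ref{thm:main}.
\end{proof}

\end{document}
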